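# Kac's conjecture and Hall Lie algebras for weighted projective lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kac's constant term conjecture for weighted projective lines, as proposed by Schiffmann: the polynomial counting absolutely indecomposable coherent sheaves of a given class takes at $q=0$ the root multiplicity of the loop Kac–Moody algebra. To this end we determine the root multiplicities of all simply-laced loop Kac–Moody algebras. Using the insertion functors of the $p$-cycle construction, we also identify the Hall Lie algebra generated by the line bundles with the positive rank part of the loop algebra.

## 1. Introduction

This paper concerns the counting of indecomposable coherent sheaves on a weighted projective line. For a quiver without loops, Kac [K2] showed that the absolutely indecomposable representations of dimension vector $\alpha$ over $\mathbb F_q$ are counted by a polynomial $A_\alpha(q)$. He conjectured that $A_\alpha(0)$ is a root multiplicity of the associated Kac–Moody algebra, and Hausel [Ha] proved this. We establish the corresponding statement for all weighted projective lines.

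To be precise, a weighted projective line $\mathbb X$ determines a star-shaped graph, a Kac–Moody algebra $\mathfrak g$, and a loop algebra $\mathcal L\mathfrak g$ given by generators and relations. The last is graded by the Grothendieck group of $\mathbb X$. Let $B_\beta(q)$ be the number of absolutely indecomposable coherent sheaves of class $\beta$ over $\mathbb F_q$.

Schiffmann [S1, Section 9] proposed analogues of Kac's statements in this setting. Crawley-Boevey [CB] proved that the classes of indecomposable sheaves are the positive roots. Schiffmann [S2] proved that $B_\beta$ is a polynomial, and Mellit [M2] found a formula for it. The assertion on constant terms can be checked in the domestic and tubular cases, where $\mathcal L\mathfrak g$ is affine or toroidal [MRY]. To our knowledge it has remained open for all wild weight types.

**Theorem 1.1** (See Theorem 4.2). *For every weight type and every class $\beta$ of a nonzero coherent sheaf,*
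$$B_\beta(0)=\dim(\mathcal L\mathfrak g)_\beta .$$

In wild type, $\mathcal L\mathfrak g$ is larger than $\mathfrak g[z^{\pm1}]$, and the first task is to find its root multiplicities. We do this for any finite graph without loops or multiple edges. Let $\mathfrak s\subset\mathcal L\mathfrak g$ be generated by the positive generators $e_{v,r}$ with $r\ge0$.

**Theorem 1.2** (See Theorem 3.3). *Let $\alpha\neq0$ be a dimension vector and write $A_\alpha(q)=\sum_k a_{\alpha,k}q^k$. For every $d\in\mathbb Z$,*
$$\dim(\mathcal L\mathfrak g)_{\alpha+d\delta}=A_\alpha(1),\qquad \dim\mathfrak s_{\alpha+d\delta}=\sum_{k\le d}a_{\alpha,k}.$$

The proof uses the functional models of Feigin–Stoyanovsky [FS], developed for classical types and in particular type $A$ in [Ge, AKS], and considered for Kac–Moody currents by Enriquez [En]. We show that for an arbitrary graph the resulting character is the series in Hua's formula [Hu]. A similar comparison for Donaldson–Thomas invariants of symmetric quivers was made by Dotsenko–Mozgovoy [DM].

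The passage to sheaves uses Lenzing's $p$-cycle construction [L] and its reduction and insertion functors, studied by Ruan [Ru]. Reduction of all weights singles out the bundles that correspond to $\mathfrak s$. Insertion allows us to enlarge the weights as far as a given computation requires. This is the main device in the proof of our third result.

**Theorem 1.3** (See Theorem 4.9). *Over $\mathbb C$, the Hall Lie algebra generated by the line bundles on $\mathbb X$ is isomorphic to the positive rank part of $\mathcal L\mathfrak g$. Its component of class $\beta$ has dimension $B_\beta(0)$.*

The loop relations were verified in Hall algebras in [S1, DJX] and in Hall Lie algebras in [CB]. Schiffmann [S1] proved that they suffice in the non-wild cases and conjectured this in general. Theorem 1.3 is the $q=1$ form of that conjecture for vector bundles. We do not treat the quantum form, to which the work of Neguţ [N] is relevant. At $q=1$ one cannot argue as in the Gabber–Kac theorem, since in wild type $\mathcal L\mathfrak g$ has nonzero ideals meeting its Cartan part trivially.

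Section 2 recalls $p$-cycles, loop algebras and the counting formulas of Hua and Mellit. Section 3 computes the root multiplicities. Section 4 contains the applications to weighted projective lines.

## 2. Preliminary

This section sets up the notation and states the results that we quote. All Lie algebras are complex.

### 2.1. The category of $p$-cycles

We follow [GL, L, Ru]. Let $\mathbb X$ have weights $p_1,\dots,p_t\ge1$ at distinct rational points $\lambda_1,\dots,\lambda_t$ of $\mathbb P^1$, with $t\geq 1$. A vector bundle $E$ on $\mathbb X$ is a bundle $E_0$ on $\mathbb P^1$ together with a $p_i$-cycle
$$E_0\subseteq E_{i,1}\subseteq\cdots\subseteq E_{i,p_i-1}\subseteq E_0(\lambda_i)$$
for each $i$. Equivalently, it is $E_0$ with the decreasing flags $F_{ij}=E_{i,p_i-j}/E_0$ in its fibres.

The associated star has vertex set $I=\{*\}\cup\{ij\mid 1\le j<p_i\}$ and arrows $ij\to i(j-1)$, where $i0=*$. We identify $K_0(\mathbb X)$ with $\mathbb Z^I\oplus\mathbb Z\delta$ as in [CB]. A bundle has class $\alpha+d\delta$, where
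$$\alpha_*=\operatorname{rk}E,\qquad \alpha_{ij}=\dim F_{ij},\qquad d=\deg E_0 .$$
Put $m_{il}=\alpha_{il}-\alpha_{i,l+1}$ for $0\le l<p_i$, with $\alpha_{i,p_i}=0$. If $\varepsilon_v$ is the standard basis of $\mathbb Z^I$, the simple sheaves at $\lambda_i$ have classes $\varepsilon_{ij}$ and $\delta-\sum_j\varepsilon_{ij}$.

The line bundles are the sheaves $\mathcal O(\vec x)$ with $\vec x=\sum l_i\vec x_i+r\vec c$, $0\le l_i<p_i$ and $\vec c=p_i\vec x_i$. The category $\operatorname{coh}\mathbb X$ is hereditary and has Serre duality
$$\operatorname{Ext}^1(E,F)\cong \operatorname{Hom}(F,E(\vec\omega))^*,\qquad \vec\omega=(t-2)\vec c-\textstyle\sum\vec x_i .$$
If at most two weights exceed $1$, every bundle is a sum of line bundles.

We need two functors.

- The *reduction* $\psi E=E_0$ is exact, and it is faithful on bundles. It sends the line bundle $\mathcal O(\vec x)$ above to $\mathcal O(r)$.
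- For weights $p_i'\ge p_i$, the *insertion* $\iota$ repeats the term $E_0$ in each cycle, that is, it sets $F_{ij}=0$ for $j\ge p_i$. It is fully faithful and exact, and it preserves classes and the normal forms $\vec x$. Its image on bundles consists of those whose class involves no new vertex.

Since weight $1$ is allowed, insertion may also create new weighted points.

### 2.2. Loop algebras

Let $\Gamma$ be a finite graph without loops or multiple edges, with vertex set $I$, Cartan matrix $(c_{uv})$ and a fixed orientation. Following [MRY, S1], the algebra $\mathcal L\mathfrak g$ has generators $e_{v,r},f_{v,r},h_{v,r}$ ($v\in I$, $r\in\mathbb Z$) and a central generator $c$. The relations are
$$[h_{u,r},h_{v,s}]=rc_{uv}\delta_{r,-s}c,\qquad [e_{u,r},f_{v,s}]=\delta_{uv}(h_{u,r+s}+r\delta_{r,-s}c),$$
$$[h_{u,r},e_{v,s}]=c_{uv}e_{v,r+s},\qquad [h_{u,r},f_{v,s}]=-c_{uv}f_{v,r+s},$$
together with the following relations and their analogues for $f$:

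- (L1) $[e_{u,r},e_{v,s}]=0$ if $u,v$ are equal or non-adjacent;
- (L2) $[e_{u,r+1},e_{v,s}]=[e_{u,r},e_{v,s+1}]$ if $u,v$ are adjacent;
- (L3) $[e_{u,r},[e_{u,r'},e_{v,s}]]=0$ if $u,v$ are adjacent.

The generators $e_{v,r},f_{v,r},h_{v,r},c$ have degrees $\varepsilon_v+r\delta$, $-\varepsilon_v+r\delta$, $r\delta$, $0$. Let $\mathcal L\mathfrak n$ be the Lie algebra presented by the $e_{v,r}$ and (L1)–(L3), and let $\mathcal L\mathfrak n^-$ be its analogue for $f$. The next lemma is standard.

**Lemma 2.1.** *We have $\mathcal L\mathfrak g=\mathcal L\mathfrak n^-\oplus\mathfrak c\oplus\mathcal L\mathfrak n$, where $\mathfrak c$ has basis $h_{v,r},c$.*

*Proof.* Omit (L1)–(L3) and their analogues. The other relations make the span of the generators a local Lie algebra. So they define an algebra $\tilde{\mathfrak n}^-\oplus\mathfrak c\oplus\tilde{\mathfrak n}$ whose outer terms are free [K1, Prop. 4].

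The ideal $\mathfrak r$ of $\tilde{\mathfrak n}$ generated by (L1)–(L3) is stable under $\mathfrak c$. Every $\operatorname{ad}f_{w,m}$ kills (L1) and (L2). On (L3), the operator $\operatorname{ad}f_{v,m}$ gives a multiple of a bracket $[e_{u,a},e_{u,b}]$. The operator $\operatorname{ad}f_{u,m}$ gives a combination of three brackets $[e_{u,a},e_{v,b}]$ with the same $a+b$ and coefficients $-2,1,1$. Both lie in $\mathfrak r$, so $\mathfrak r$ is an ideal of the whole algebra. The same holds on the negative side. ∎

### 2.3. The formulas of Hua and Mellit

Write Exp for the plethystic exponential and Log for its inverse. Let $\mathsf q(\gamma)=\sum_v\gamma_v^2-\sum_{u\to v}\gamma_u\gamma_v$ be the Tits form.

For a tuple of partitions $\mu=(\mu^v)_{v\in I}$, let $|\mu|\in\mathbb N^I$ be the vector of sizes, and let $\gamma_s\in\mathbb N^I$ be the vector of lengths of the $s$-th columns. Put $\mathsf q(\mu)=\sum_s\mathsf q(\gamma_s)$. Let $b_\mu(T)$ be the product of the factors $(1-T)\cdots(1-T^k)$, where $k$ runs over the multiplicities of the parts of all $\mu^v$. Hua's formula [Hu], with $q=T^{-1}$, reads
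$$\sum_\mu\frac{T^{\mathsf q(\mu)}}{b_\mu(T)}X^{|\mu|}=\operatorname{Exp}\Big(\sum_{\alpha\ne0}\frac{T\,A_\alpha(T^{-1})}{1-T}X^\alpha\Big).\tag{2.1}$$

Now return to $\mathbb X$. Take variables $x_i=(x_{il})_{0\le l<p_i}$ and put $x^\alpha=\prod x_{il}^{m_{il}}$. Following [HLR1], define
$$\Omega=\sum_\nu\frac{\prod_{i=1}^t\tilde H_\nu(x_i;q,T)}{\prod_{\square\in\nu}(q^{a}-T^{l+1})(q^{a+1}-T^{l})},\qquad (q-1)(1-T)\operatorname{Log}\Omega=\sum_\alpha\mathbb H_\alpha(q,T)\,x^\alpha .$$
Here $\nu$ runs over partitions, $\tilde H_\nu$ is the modified Macdonald polynomial, and $a,l$ are the arm and leg lengths.

**Theorem 2.2** (Mellit).

1. [M2] *Over $\mathbb F_q$, let $E$ run over the isomorphism classes of bundles on $\mathbb X$ such that $\psi E$ has no subbundle of positive degree. Write $\alpha+d\delta$ for the class of $E$ and $\operatorname{Nil}E$ for its set of nilpotent endomorphisms. Then*
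$$\sum_E\frac{|\operatorname{Nil}E|}{|\operatorname{Aut}E|}\,T^{-d}x^\alpha=\Omega .$$
2. [M1] *Each $\mathbb H_\alpha$ lies in $\mathbb Z[q,T]$.*

Since $\tilde H_\nu(x;q,T)=\tilde H_{\nu'}(x;T,q)$, and the denominators have the same symmetry, we have
$$\mathbb H_\alpha(q,T)=\mathbb H_\alpha(T,q).\tag{2.2}$$

## 3. Root multiplicities of loop algebras

In this section $\Gamma$ is any graph as in Section 2.2. Put $U=U(\mathcal L\mathfrak n)$, and let $\mathfrak s$ be the subalgebra of $\mathcal L\mathfrak n$ generated by the $e_{v,r}$ with $r\ge0$. We compute the character of $M=U/U\mathfrak s$ through its dual.

### 3.1. Linear forms and rational functions

Fix $0\neq\alpha\in\mathbb N^I$ and put $N=\sum\alpha_v$. Take variables $z_1,\dots,z_N$ with colours $\kappa(a)\in I$, where the colour $v$ occurs $\alpha_v$ times. Put
$$D=\prod_{\kappa(a)\to\kappa(b)}(z_a-z_b).$$
Let $W_\alpha$ be the space of functions $f/D$, where $f$ is a polynomial, symmetric in the variables of each colour, such that
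$$f|_{z_a=z_b=z_c}=0\quad\text{whenever } a\ne b \text{ and } \kappa(a)=\kappa(b)\text{ is adjacent to }\kappa(c).\tag{3.1}$$

Write $e_v(z)=\sum_re_{v,r}z^{-r-1}$. For a linear form $\xi$ on $U$ and an ordering $\sigma$ of the variables, put
$$G_\sigma=\xi\big(e_{\kappa(\sigma1)}(z_{\sigma1})\cdots e_{\kappa(\sigma N)}(z_{\sigma N})\big).$$
We say that a rational function $F$ *represents* $\xi$ if each $G_\sigma$ is the expansion of $F$ for $|z_{\sigma1}|\gg\cdots\gg|z_{\sigma N}|$.

**Lemma 3.1.** *Representation identifies the dual of $M_{\alpha+d\delta}$ with the part of $W_\alpha$ of degree $-d-N$.*

*Proof.* First, each $m\in M$ is killed by $e_{v,r}$ for $r\gg0$. This is true for $m=1$. It passes from $m$ to $e_{u,s}m$ because
$$e_{v,r}e_{u,s}m=e_{u,s}e_{v,r}m+[e_{v,r-k},e_{u,s+k}]m,$$
where we take first $k$ and then $r$ large. So, for a form $\xi$ on $M_{\alpha+d\delta}$, the series $G_\sigma$ lies in the field $\mathbb C((z_{\sigma1}))\cdots((z_{\sigma N}))$.

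By (L1) and (L2), the series $f=DG_\sigma$ does not depend on $\sigma$. Hence it is symmetric in each colour. It has no negative power of the last variable, and therefore none of any variable. Being homogeneous, it is a polynomial. Thus $f/D$ represents $\xi$.

Conversely, let $f$ be a homogeneous polynomial that is symmetric in each colour. The expansions of $f/D$ define a form on the free associative algebra on the $e_{v,r}$. This form kills the ideal generated by (L1) and (L2). It also kills the words ending in some $e_{v,r}$ with $r\geq0$.

It remains to compare (L3) with (3.1). Take three consecutive letters with variables as in (3.1), and write $f/D=g/((z_a-z_c)(z_b-z_c))$. Expand $g$ in the other variables. The coefficients are Laurent polynomials in $z_a,z_b,z_c$, independent of the order of these three letters. The two expansions of $1/(z-w)$ differ by the formal delta function $\delta(z,w)$. So the double commutator has value $\delta(z_a,z_c)\delta(z_b,z_c)\,g$, which vanishes exactly when (3.1) holds. ∎

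### 3.2. The filtration by multipartitions

For $|\mu|=\alpha$, place the variables of colour $v$ in the boxes of $\mu^v$. The $s$-th *column* of $\mu$ is the union of the $s$-th columns of all $\mu^v$. Put
$$\Theta_\mu=\prod_{\text{columns}}\ \frac{\prod_{a<b,\ \kappa(a)=\kappa(b)}(z_a-z_b)^2}{\prod_{\kappa(a)\to\kappa(b)}(z_a-z_b)},$$
where $a,b$ lie in the given column. This function has degree $\mathsf q(\mu)-N$.

Call a polynomial *$\mu$-symmetric* if it is symmetric in the variables of each colour within each column. Let Sym denote summation over the permutations preserving colours.

**Proposition 3.2.** *The functions $\operatorname{Sym}(g\Theta_\mu)$, with $g$ a $\mu$-symmetric polynomial, lie in $W_\alpha$ and span it. The Hilbert series of $W_\alpha$ is*
$$T^{-N}\sum_{|\mu|=\alpha}T^{\mathsf q(\mu)}/b_\mu(T).$$

*Proof.* We work with the numerators $f$. For a row $\rho$ of $\mu$, write $n_\rho$ for its length. Let $\phi_\mu$ set all variables in the row $\rho$ equal to a new variable $y_\rho$. Let $R_\mu$ be the ring of polynomials in the $y_\rho$ that are symmetric in the rows of equal colour and length. Its Hilbert series is $1/b_\mu(T)$. Put
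$$P_\mu=\prod_{\substack{\rho<\rho'\\ \kappa(\rho)=\kappa(\rho')}}(y_\rho-y_{\rho'})^{2\min(n_\rho,n_{\rho'})}\prod_{\kappa(\rho)\to\kappa(\rho')}(y_\rho-y_{\rho'})^{n_\rho n_{\rho'}-\min(n_\rho,n_{\rho'})}\ \in R_\mu .$$

Order partitions lexicographically, and tuples lexicographically for a fixed order of $I$. Let $W^\mu$ consist of the numerators killed by all $\phi_\nu$ with $\nu>\mu$. These spaces filter $W_\alpha$. The smallest tuple has rows of length one, so its $\phi$ is injective. Hence the successive quotients are the spaces $\phi_\mu(W^\mu)$. We claim that
$$\phi_\mu(W^\mu)=P_\mu R_\mu .$$

*The inclusion $\subseteq$.* Let $f\in W^\mu$. Take rows $\rho\neq\rho'$ of lengths $a\ge b$. Specialize all rows except $\rho'$, and call the result $f'$. Let $w$ be a variable in $\rho'$.

Suppose the two rows have the same colour. Setting $w=y_\rho$ gives the specialization for a larger tuple, in which the parts $a,b$ are replaced by $a+1,1,\dots,1$. So $f'|_{w=y_\rho}=0$. Differentiating this identity in $y_\rho$ and using symmetry gives $(a+1)\partial_wf'|_{w=y_\rho}=0$. Thus $(w-y_\rho)^2$ divides $f'$.

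Suppose the colours are adjacent. By (3.1), $f$ vanishes when any two of the $a$ differences $z-w$, with $z$ in $\rho$, vanish. So $f$ lies in the ideal generated by the products of $a-1$ of these differences. Thus $(w-y_\rho)^{a-1}$ divides $f'$.

These statements hold for each of the $b$ variables $w$. Hence $(y_\rho-y_{\rho'})$ divides $\phi_\mu(f)$ to order $2b$ in the first case and $b(a-1)$ in the second. So $P_\mu$ divides $\phi_\mu(f)\in R_\mu$.

*The inclusion $\supseteq$.* The polynomial $D\Theta_\mu$ has a factor $(z_a-z_b)^2$ for each pair of equal colour in the same column. It has a factor $z_a-z_b$ for each arrow $\kappa(a)\to\kappa(b)$ between different columns. Three variables as in (3.1) either lie in one column or include such an arrow. So $f=\operatorname{Sym}(gD\Theta_\mu)$ satisfies (3.1).

A term of $f$ survives $\phi_\nu$ only if every row of $\nu$ meets each permuted column at most once. This forces $\mu^v$ to dominate $\nu^v$ for all $v$. Hence $f\in W^\mu$.

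For $\nu=\mu$, it forces the row $\rho$ to meet exactly the first $n_\rho$ columns. All surviving terms therefore have the same value, and $\phi_\mu(f)$ is a positive multiple of $P_\mu\phi_\mu(g)$. In a fixed colour, the difference between the power sums of the columns $s$ and $s+1$ specializes to a power sum of the rows of length $s$. So $\phi_\mu(g)$ runs through $R_\mu$.

This proves the claim and the spanning assertion. The Hilbert series follows from $\deg P_\mu-\deg D=\deg\Theta_\mu$. ∎

### 3.3. Multiplicities

For each $v\in I$, the map $e_{u,r}\mapsto e_{u,r-\delta_{uv}}$ preserves (L1)–(L3). It defines an automorphism $\tau_v$ of $\mathcal L\mathfrak n$, which changes the degree $\alpha+d\delta$ to $\alpha+(d-\alpha_v)\delta$.

**Theorem 3.3.** *Let $0\ne\alpha\in\mathbb N^I$ and $A_\alpha(q)=\sum a_{\alpha,k}q^k$. For every $d\in\mathbb Z$,*
$$\dim(\mathcal L\mathfrak g)_{\alpha+d\delta}=A_\alpha(1),\qquad \dim\mathfrak s_{\alpha+d\delta}=\sum_{k\le d}a_{\alpha,k}.$$

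*Proof.* By Lemma 3.1 and Proposition 3.2, the series $\sum\dim M_{\alpha+d\delta}\,T^{-d}X^\alpha$ is the left side of (2.1). By the Poincaré–Birkhoff–Witt theorem, $M$ has the character of the symmetric algebra on $\mathcal L\mathfrak n/\mathfrak s$. Taking Log gives
$$\sum_d\dim(\mathcal L\mathfrak n/\mathfrak s)_{\alpha+d\delta}\,T^{-d}=\frac{T\,A_\alpha(T^{-1})}{1-T}.$$
Therefore $\dim(\mathcal L\mathfrak n/\mathfrak s)_{\alpha+d\delta}=\sum_{k>d}a_{\alpha,k}$.

For $d<0$ we have $\mathfrak s_{\alpha+d\delta}=0$, so $\dim\mathcal L\mathfrak n_{\alpha+d\delta}=A_\alpha(1)$. A power of some $\tau_v$ moves any $d$ into this range. The first formula now follows from Lemma 2.1, and the second by subtraction. ∎

In particular, the theorem recovers the positivity $a_{\alpha,k}\geq 0$ of [HLR2] for these graphs.

We need one more consequence. Let $\Theta_\alpha$ be the function $\Theta_\mu$ for the tuple with a single column, and let $\xi_\alpha$ be the form that it represents. Let $\partial_{v,r}$ be the derivation of $\mathcal L\mathfrak n$ with $\partial_{v,r}e_{u,s}=\delta_{uv}e_{u,s+r}$.

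**Proposition 3.4.** *Let $x\in\mathcal L\mathfrak n_{\alpha+d\delta}$. If $\xi_\alpha(Px)=0$ for every product $P$ of derivations $\partial_{v,r}$, including the empty product, then $x=0$.*

*Proof.* Composing a form with $\partial_{v,r}$ multiplies its representing function by the $r$-th power sum of the variables of colour $v$. So the hypothesis says that $x$ is killed by $g\Theta_\alpha$ for all Laurent polynomials $g$ symmetric in each colour. This condition is invariant under the $\tau_v$. We may therefore assume $d<0$.

If $\mu$ has at least two columns, $\operatorname{Sym}(g\Theta_\mu)$ represents a sum of convolution products of forms that vanish on $1$. Such forms kill the primitive element $x$. By Proposition 3.2, all of $W_\alpha$ kills $x$. Hence $x\in U\mathfrak s\cap\mathcal L\mathfrak n=\mathfrak s$, and $d<0$ gives $x=0$. ∎

## 4. Kac's conjecture and Hall Lie algebras for weighted projective lines

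From now on $\Gamma$ is the star of $\mathbb X$. We first treat the counting problem over finite fields and then the Hall Lie algebra over $\mathbb C$.

### 4.1. Constant terms

Let $B^+_\beta(q)$ count the absolutely indecomposable bundles $E$ of class $\beta$ whose reduction $\psi E$ is globally generated. The next lemma is essentially contained in [M2, HLR1]. We put $\mathbb H_\alpha=0$ if some $m_{il}$ is negative.

**Lemma 4.1.** *Let $\alpha\in\mathbb N^I$ with $\alpha_*>0$. Then:*

1. $\sum_dB^+_{\alpha+d\delta}(q)T^d=\mathbb H_\alpha(q,T)/(1-T)$;
2. $B_{\alpha+d\delta}(q)=\mathbb H_\alpha(q,1)$ *for all $d$;*
3. $A_\alpha(q)=\mathbb H_\alpha(q,0)$.

*Proof.* (1) Let $B^-_\beta$ count the absolutely indecomposable bundles among those in Theorem 2.2(1). By Krull–Schmidt and Galois descent [S2, Section 2], the sum in that theorem equals
$$\exp\sum_{j\ge1}\sum_{\alpha,d}\frac{B^-_{\alpha+d\delta}(q^j)}{j(q^j-1)}\,T^{-jd}x^{j\alpha}.$$
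This holds over all finite extensions of the ground field. Induction on the rank gives $\sum_d B^-_{\alpha+d\delta}T^{-d}=\mathbb H_\alpha/(1-T)$.

Now dualize $E_0$ and take the annihilator flags. This changes the sign of $d$ and reverses each sequence $(m_{il})_l$. Since $\Omega$ is symmetric in each set $x_i$, statement (1) follows.

(2) Suppose that two consecutive degrees in the splitting type of $\psi E$ differ by more than $t$. Let $E'\subset E$ be the subbundle given by the higher degrees, with the induced flags, and put $E''=E/E'$. Then
$$\operatorname{Ext}^1(E'',E')^*\cong\operatorname{Hom}(E',E''(\vec\omega))\subseteq\operatorname{Hom}(\psi E',(\psi E'')(t))=0,$$
so $E$ decomposes. Hence $B_{\alpha+d\delta}=B^+_{\alpha+d\delta}$ for $d\gg0$. Twisting by $\vec c$ increases $d$ by $\alpha_*$ without changing $B$. Now apply (1) and Theorem 2.2(2).

(3) A globally generated bundle of degree zero on $\mathbb P^1$ is trivial. So $B^+_\alpha$ counts absolutely indecomposable vector spaces with flags. These are the absolutely indecomposable representations of the star with nonzero central space, since the arm maps of such a representation are injective. ∎

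**Theorem 4.2.** *For every class $\beta$ of a nonzero coherent sheaf, $B_\beta(0)=\dim(\mathcal L\mathfrak g)_\beta$. If $\beta$ has positive rank, then also $B^+_\beta(0)=\dim\mathfrak s_\beta$.*

*Proof.* Write $\beta=\alpha+d\delta$ and suppose $\alpha_*>0$. If $\alpha$ has a negative entry, all four numbers vanish. Otherwise (2.2) and Lemma 4.1(3) give
$$\mathbb H_\alpha(0,T)=A_\alpha(T).$$
By Lemma 4.1(1) and (2), we get $B_\beta(0)=A_\alpha(1)$ and $B^+_\beta(0)=\sum_{k\le d}a_{\alpha,k}$. Theorem 3.3 gives both assertions.

Suppose $\alpha_*=0$. The sheaves are then torsion, and the indecomposable ones are uniserial. If $\alpha\ne0$, then $B_\beta=1$ when $\pm\alpha$ is a positive root of one arm, and $B_\beta=0$ otherwise. This agrees with Lemma 2.1 and Theorem 3.3, applied to both halves of $\mathcal L\mathfrak g$.

If $\alpha=0$, there is one absolutely indecomposable sheaf at each ordinary rational point, and there are $p_i$ at $\lambda_i$. Thus $B_\beta=q+1+\sum(p_i-1)$. Its constant term is $|I|=\dim\mathfrak c_{d\delta}$. ∎

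**Remark 4.3.** (1) Take weight type $(2,2,2,2,2)$ and $\alpha=(2;1,1,1,1,1)$. Counting five-tuples of points of $\mathbb P^1$ with at least three distinct entries, up to $PGL_2$, gives $A_\alpha=q^2+5q+11$. So $B_{\alpha+d\delta}(0)=17$, whereas the multiplicity in $\mathfrak g[z^{\pm1}]$ is $11$.

(2) The indecomposable modules of positive rank over the canonical algebra of $\mathbb X$ are the indecomposable bundles with $\operatorname{Ext}^1(\mathcal O(\vec c),E)=0$, by [GL] and heredity. The adjunction between insertion and reduction identifies this group with $\operatorname{Ext}^1(\mathcal O(1),\psi E)$. So these modules are counted by $B^+$, and Theorem 4.2 also determines their constant terms.

### 4.2. The Hall Lie algebra

We now work over $\mathbb C$. Let $V$ be the vector space with basis the line bundles. For a word $w=L_1\cdots L_n\in V^{\otimes n}$ and a bundle $E$, let $\langle w,E\rangle$ be the Euler characteristic of the variety of flags
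$$E=E^0\supset E^1\supset\cdots\supset E^n=0,\qquad E^{a-1}/E^a\cong L_a .$$

The elements of the tensor algebra $T(V)$ that pair to zero with every bundle form an ideal $K$. The quotient $T(V)/K$ is the subalgebra generated by the line bundles in the Hall algebra of constructible functions. The *Hall Lie algebra* $\mathfrak H$ is its Lie subalgebra generated by $V$. Elements of $\mathfrak H$ vanish on decomposable bundles [Ri, Jo].

If $K'$ is the corresponding ideal after an insertion of weights, the description of the image of $\iota$ gives
$$K=K'\cap T(V).\tag{4.1}$$

Identify $V$ with $C[z^{\pm1}]$, where $C=\bigotimes_i\mathbb C^{p_i}$, by
$$\mathcal O\big(\textstyle\sum l_i\vec x_i+r\vec c\big)=\eta_{l_1}\otimes\cdots\otimes\eta_{l_t}\,z^r .$$
Here $\eta_0,\dots,\eta_{p_i-1}$ is the standard basis. We write $\mathsf E_{ll'}$ for the matrix units. The Lie algebra $\mathfrak l=\bigoplus_i\mathfrak{gl}_{p_i}[z^{\pm1}]$ acts on $T(V)$ by derivations.

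**Lemma 4.4.** *The ideal $K$ is stable under $\mathfrak l$.*

*Proof.* Assume first $p_i\geq2$, and let $S$ be a simple sheaf at $\lambda_i$. Let $T_S$ be the derivation that sends $L$ to $L(\vec x_i)$ if $L(\vec x_i)/L\cong S$, and to zero otherwise. We claim that
$$\langle T_Sw,E\rangle=\int_{E'\subset E,\ E/E'\cong S}\langle w,E'\rangle\,d\chi .$$

Flags of subbundles in $E'$ and in $E$ correspond by saturation, and exactly one factor changes. Fix a flag in $E$ and an index $a$ such that $E^{a-1}/E^a$ maps onto $S$. The subsheaves $E'$ that change this factor correspond to the extensions of that map to $E/E^a$. They form a nonempty affine space, since $\operatorname{Ext}^1(E/E^{a-1},S)=0$. This proves the claim, so $T_S$ preserves $K$.

The operators $T_S$ are $\mathsf E_{l,l-1}$ and $z\mathsf E_{0,p_i-1}$. Duality of bundles reverses words and preserves $K$. Conjugating by it gives $\mathsf E_{l-1,l}$ and $z^{-1}\mathsf E_{p_i-1,0}$. Together these generate $\mathfrak{sl}_{p_i}[z^{\pm1}]$.

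For general $p_i$, insert one more weight at $\lambda_i$. An element $Y\in\mathfrak{gl}_{p_i}[z^{\pm1}]$ acts on $T(V)$ as the traceless element $Y-\operatorname{tr}(Y)\mathsf E_{p_ip_i}$ does. Now use (4.1). ∎

The bundles of class $2\varepsilon_*+d\delta$ or $2\varepsilon_*+\varepsilon_{i1}+d\delta$ are inserted from a line with at most one weighted point, so they decompose. Hence, in $\mathfrak H$,
$$[\mathcal O(r\vec c),\mathcal O(s\vec c)]=0,\qquad[\mathcal O(r\vec c),\mathcal O(\vec x_i+s\vec c)]=0 .\tag{4.2}$$

Let $\mathfrak u\subset\mathcal L\mathfrak n$ be the sum of the components with $\alpha_*>0$. It is generated by its part $\mathfrak u_1$ of rank one.

**Proposition 4.5.** *There is a homomorphism $\Phi:\mathcal L\mathfrak n\to\mathfrak l\ltimes\mathfrak H$ with*
$$e_{*,r}\mapsto\mathcal O(r\vec c),\qquad e_{ij,r}\mapsto z^r\mathsf E_{j,j-1}\in\mathfrak{gl}_{p_i}[z^{\pm1}] .$$
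*It maps $\mathfrak u_1$ bijectively onto $V$ and $\mathfrak u$ onto $\mathfrak H$. Its kernel is stable under all $\partial_{v,r}$.*

*Proof.* The relations involving $e_*$ twice are (4.2). The others are identities in $\mathfrak l$ or in its module $V$.

For each $i$, apply $\operatorname{ad}e_{i1,0},\dots,\operatorname{ad}e_{il_i,0}$ in turn to $e_{*,r}$. The resulting element maps to $\eta_{l_1}\otimes\cdots\otimes\eta_{l_t}z^r$. These elements form a basis of $\mathfrak u_1$ by Theorem 3.3, since their dimension vectors are exactly those with $\alpha_*=1$ and $A_\alpha\neq0$, and $A_\alpha=1$ for each.

Finally, $\Phi$ intertwines $\partial_{ij,r}$ with $\operatorname{ad}(z^r\sum_{l\ge j}\mathsf E_{ll})$. It intertwines $\partial_{*,r}$ with $\operatorname{ad}(z^r\mathrm{id})$, taken in the first summand of $\mathfrak l$. ∎

Write $V\otimes V=(C\otimes C)[z^{\pm1},w^{\pm1}]$ and $C\otimes C=\bigoplus_JC_J$. Here $J\subseteq\{1,\dots,t\}$, and $C_J$ has the factor $\Lambda^2\mathbb C^{p_i}$ for $i\in J$ and $S^2\mathbb C^{p_i}$ for $i\notin J$.

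**Lemma 4.6.** *Assume all $p_i\ge2$. The bracket $V\otimes V\to\mathfrak H$ kills $(z-w)^{\max(|J|-1,0)}C_J[z^{\pm1},w^{\pm1}]$.*

*Proof.* Let $R$ be the largest $\mathbb C[z^{\pm1},w^{\pm1}]$-submodule killed by the bracket. By Lemma 4.4 it is stable under $\mathfrak l$. So it is stable under $Y\otimes1+1\otimes Y$ and $(z-w)Y\otimes1$ for $Y\in\mathfrak{gl}_{p_i}$.

The $C_J$ are pairwise non-isomorphic irreducible modules over $\bigoplus\mathfrak{gl}_{p_i}$. Hence (4.2) shows that $R$ contains $C_J$ for $|J|\le1$. For $i\notin J$, some $Y\otimes1$ has a nonzero component $C_J\to C_{J\cup\{i\}}$. Induction on $|J|$ completes the proof. ∎

### 4.3. A Whittaker form

Fix integers $n,p\geq1$. In this subsection we assume $t\ge3$ and $p_i\ge\max(4,p+n)$ for all $i$. Then $\vec\omega$ has positive degree. Put
$$L_k=\mathcal O\Big(\big((t-2)(k-1)-1\big)\vec c+(p+n-k)\textstyle\sum_i\vec x_i\Big),\qquad 1\le k\le n,$$
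so that $L_{k+1}=L_k(\vec\omega)$. Let $\alpha+d\delta$ be the class of $\bigoplus L_k$. Then $d=(t-2)\binom n2-n$, and $m_{il}=1$ for $p\le l<p+n$.

Serre duality gives $\operatorname{Ext}^1(L_k,L_{k+1})=\mathbb C$ and $\operatorname{Ext}^1(L_k,L_{k'})=0$ for $k'>k+1$. Consider a bundle with a filtration $E=F_1\supset\cdots\supset F_{n+1}=0$ and identifications $F_k/F_{k+1}=L_k$. The vanishing just noted gives
$$\operatorname{Ext}^1(E/F_k,F_k)\cong\operatorname{Ext}^1(L_{k-1},L_k)\qquad(2\le k\le n).\tag{4.3}$$
So these filtered bundles $E_u$ are classified by $u\in\mathbb C^{n-1}$. Define a linear form on $V^{\otimes n}$ by
$$\mathsf w(w)=\sum_{u\in\{0,1\}^{n-1}}(-1)^{u_1+\cdots+u_{n-1}}\langle w,E_u\rangle .$$
It vanishes on $K$. It is an Euler characteristic version of the Whittaker coefficient of an Eisenstein series, and the next lemma adapts the classical cancellation for such coefficients.

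**Lemma 4.7.** *The form $\mathsf w$ is nonzero. It vanishes on every word whose last letter $L$ satisfies $\deg\psi L\ge0$.*

*Proof.* For a word $w'L$, the number $\langle w'L,E\rangle$ is the integral of $\langle w',E/L\rangle$ over the subbundles of $E$ isomorphic to $L$.

Consider those contained in $F_k$ but not in $F_{k+1}$, where $k\ge2$. Put $Q=E/F_k$. The maps
$$\operatorname{Ext}^1(Q,L)\to\operatorname{Ext}^1(L_{k-1},L)\to\operatorname{Ext}^1(L_{k-1},L_k)$$
are surjective. This holds for the first by heredity, and for the second because $L\to L_k$ has torsion cokernel. By (4.3), every extension of $Q$ by $F_k$ therefore splits after pushing out to $F_k/L$. So $E_u/L\cong Q\oplus F_k/L$, whatever the value of $u_{k-1}$. The contributions of $u_{k-1}=0$ and $u_{k-1}=1$ cancel.

Only subbundles with a nonzero map to $L_1$ remain. There are none if $\deg\psi L\ge0$, because $\deg\psi L_1=-1$.

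If $L=L_1$, they exist only for $u_1=0$. They then form an affine space, and the quotient is $F_2$. Induction on $n$ gives $\mathsf w(L_n\cdots L_1)=1$. ∎

Identify $\mathfrak u_1$ with $V$ through $\Phi$. Multiplication $V^{\otimes n}\to U$ then lets us regard $\xi_\alpha$ as a form on $V^{\otimes n}$.

**Proposition 4.8.** *On $V^{\otimes n}$, the form $\mathsf w$ is a nonzero multiple of $\xi_\alpha$.*

*Proof.* Put $\Delta=\prod_{a<b}(z_a-z_b)$. To a form $\xi$ on $V^{\otimes n}$ attach the series with values in $(C^{\otimes n})^*$ given by
$$G_\xi(v_1\otimes\cdots\otimes v_n)=\sum_r\xi(v_1z^{r_1}\otimes\cdots\otimes v_nz^{r_n})\,z_1^{-r_1-1}\cdots z_n^{-r_n-1}.$$
Both of our forms are supported on the basis tensors in which each arm carries a permutation of $p,\dots,p+n-1$. Let $\operatorname{sgn}$ be the form on these tensors given by the product of the $t$ signs. We show that both series are nonzero multiples of the expansion of $\Delta^{2-t}\operatorname{sgn}$.

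*The form $\xi_\alpha$.* Use the basis of $\mathfrak u_1$ from Proposition 4.5. Each bracket with a generator $e_{ij,0}$ takes the residue at a simple pole of $\Theta_\alpha$. This identifies a variable of colour $ij$ with one of colour $i(j-1)$.

After all residues are taken, the central colour contributes $\Delta^2$. Suppose that the letters $a,b$ have indices $l_a>l_b$ in the $i$-th arm. That arm contributes
$$(z_a-z_b)^{2l_b}(z_a-z_b)^{-l_b-1}(z_b-z_a)^{-l_b}=(-1)^{l_b}(z_a-z_b)^{-1}.$$
The product of the signs $(-1)^{l_b}$ over all pairs does not depend on the permutations. So we obtain $\pm\Delta^{2-t}\operatorname{sgn}$.

*The form $\mathsf w$.* Write $G=G_{\mathsf w}$. Subbundles of a fixed bundle have degrees bounded above, so $G$ has values in $\mathbb C((z_1))\cdots((z_n))$. By Lemma 4.7 it has no negative power of $z_n$. By Lemma 4.6, the factor $\Delta^{t-1}$ kills all commutators of adjacent letters.

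As in Lemma 3.1, it follows that $\Delta^{t-1}G$ is a polynomial. Moreover, $G$ is the expansion of a rational function that is invariant under simultaneous permutation of variables and tensor factors. Its degree is $-d-n=(2-t)\binom n2$.

Decompose $G$ into components $G_J$ with respect to two adjacent tensor factors $a,a+1$. By Lemma 4.6, the two expansions of $(z_a-z_{a+1})^{\max(|J|-1,0)}G_J$ agree. So this function has no pole on $z_a=z_{a+1}$. Also $G_J$ has parity $(-1)^{|J|}$ under exchange of these two variables. Its pole order is therefore at most $\max(|J|-2,0)$.

By symmetry, $\Delta^{t-2}G$ has no pole on any diagonal. It is a polynomial of degree zero, hence a constant. Since $t\geq 3$, a pole of order $t-2$ is possible only for $J=\{1,\dots,t\}$. So this constant is alternating in each arm separately, and it is a multiple of $\operatorname{sgn}$. It is nonzero by Lemma 4.7. ∎

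### 4.4. The isomorphism

We now allow arbitrary weights again and use insertion to reach the situation of Section 4.3.

**Theorem 4.9.** *The map $\Phi:\mathfrak u\to\mathfrak H$ is an isomorphism of graded Lie algebras. In particular, $\dim\mathfrak H_\beta=B_\beta(0)$ for every class $\beta$ of positive rank.*

*Proof.* Only injectivity remains. Suppose that $x\neq0$ is a homogeneous element of the kernel, of rank $n$. Put $p=\max p_i$.

Insert weights so that there are at least three weighted points and all weights are at least $\max(4,p+n)$. The old algebra $\mathcal L\mathfrak n$ is a retract of the new one, as one sees by killing the new generators. So $x$ remains nonzero, and by (4.1) it remains in the kernel. Its class $\alpha+d\delta$ satisfies $m_{il}\geq0$ and $\sum_lm_{il}=n$, with $m_{il}=0$ for $l\ge p$.

Suppose that $l<l'$ and $m_{il}>0=m_{il'}$. Put $\gamma=\varepsilon_{i,l+1}+\cdots+\varepsilon_{il'}$. The Cartan pairing of $\alpha$ with $\gamma$ is $m_{il'}-m_{il}<0$.

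The $\mathfrak{sl}_2$-triple of $\gamma$ in $\mathcal L\mathfrak g$ acts on the part of $\mathfrak u$ with fixed rank $n$ and fixed $d$. This part is finite-dimensional by Theorem 3.3. Hence $[e_\gamma,x]\neq0$. This element lies in the kernel. In its class, $m_{il}$ has decreased by one and $m_{il'}=1$.

Perform this step $n$ times in each arm, with $l<p$ and $l'=p,\dots,p+n-1$. We obtain a nonzero element $x'$ of the kernel whose dimension vector $\alpha'$ is the one in Section 4.3.

Let $P$ be a product of derivations $\partial_{v,r}$. By Proposition 4.5, $Px'$ lies in the kernel. It is thus the image of a Lie element of $V^{\otimes n}$ that belongs to $K$. The form $\mathsf w$ vanishes on $K$, so Proposition 4.8 gives $\xi_{\alpha'}(Px')=0$. Proposition 3.4 now yields $x'=0$, a contradiction.

The dimension formula follows from Theorem 4.2. ∎
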